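# On the Hardness of Local Operations and Classical Communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study whether a given quantum task can be carried out by local operations and classical communication (LOCC). The tasks are converting one bipartite mixed state into another, implementing a measurement, and discriminating states with a prescribed success probability. All three are undecidable, for two parties in a fixed dimension. They are $\Sigma^0_1$-complete for protocols with finitely many rounds and $\Pi^0_1$-complete for limits of such protocols. The same reduction shows that it is undecidable whether a finite randomized two-party function has a perfectly secure protocol. We then prove that every LOCC operation lies within $\varepsilon$ of one whose number of rounds is polynomial in the dimension and in $1/\varepsilon$. Optimal LOCC performance can therefore be computed to any precision.

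## 1 Introduction

**Motivations.** In an LOCC protocol, distant parties take turns measuring their own systems and announcing the results. Entanglement is defined as the resource that such protocols cannot create. A basic problem of the theory is thus to tell whether a state $\rho$ can be converted into a state $\sigma$ by LOCC. Nielsen solved it for bipartite pure states in 1999 [17]. No criterion has been found for mixed states.

The situation for measurements is similar. Peres and Wootters asked whether LOCC can discriminate product states as well as a global measurement can [19]. Bennett et al. then found a measurement in a product basis that LOCC cannot even approximate [5]. Many necessary conditions followed, but no general test.

The obstacle is the number of rounds, which is unbounded even in a fixed dimension. It also obstructs numerical work: optimizing over $r$ rounds says little about LOCC unless one knows how much further rounds can add.

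Avanzini, Moser, Péchoux and Perdrix [1] deal with unbounded loops in quantum programs by two means. They restrict amplitudes to algebraic numbers, so that finite-step approximants are computable and questions about their limit can be located in the arithmetical hierarchy. They also bound that limit by upper invariants, which they find using the theory of real closed fields. We apply this approach to LOCC, which they do not consider. Here no program is given, and there are no integer variables in which to run a Turing machine. The computation has to be forced by the task alone.

**Contributions.** Our first result is that conversion, implementation and discrimination are undecidable. We determine their exact level for finite protocols and for their limits (Theorem 1 and Table 1). Conversion is undecidable even from one fixed state of rank three. The other two problems are undecidable even if one party holds a single qubit.

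The reduction uses diagonal matrices, so it also applies to classical protocols. Beaver [4] and Kushilevitz [15] characterized the deterministic two-party functions that can be evaluated with perfect security. The randomized case has been a long-standing open problem [10, 3]. We show that it has no decidable characterization (Corollary 1).

Our second result is a rate of convergence. For two parties of dimension $d$, every LOCC operation is approximated within $\varepsilon$ in $O(d^{10}/\varepsilon^3)$ rounds. Theorem 2 gives the bound for any number of parties. Its proof turns the finite-round values into an upper invariant.

**Related work.** Chitambar et al. [8] define the finite-round, infinite-round and limit classes and separate them. They also show that boundedly many messages suffice when the number of rounds is fixed. Cohen [9] constructs finite protocols for measurements when they exist, and [13] gives necessary conditions for limit protocols. Gour [11] shows that finitely many entanglement monotones cannot characterize mixed-state conversion. Conversion is NP-hard, since it includes separability testing [12]. Decidability in quantum information is discussed more broadly in [23]. We know of no earlier undecidability result for our three problems, and of no general rate of convergence in the number of rounds.

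Basu et al. [3] decide secure evaluation for a given number of rounds, using lamination hulls. The classical result closest to Theorem 2 is that of Braverman and Schneider [7] on information complexity, whose round bound is exponential in the number of inputs.

Several tools are borrowed. Alternating splittings, their duality with separately convex functions, and configurations that force infinitely many splittings go back to Aumann and Hart [2]. Iterated concave envelopes describe interactive protocols in [16]. Smoothing an approximate value function into a supersolution is a method of Krylov [14]. We also use the stochastic embedding of Turakainen [22] and the spanning argument for weighted automata [20].

## 2 LOCC protocols

### 2.1 Syntax

There are $m$ parties, with input dimensions $d_1,\dots,d_m$ and finite output dimensions. We put $D=d_1\cdots d_m$.

**Definition 1.** A *protocol* is a finitely branching rooted tree whose nodes are labelled by tuples $(A_1,\dots,A_m)$ of positive semidefinite matrices, subject to three conditions.

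- The root is labelled $(I,\dots,I)$.
- Each inner node belongs to a party $p$. Its children agree with it outside entry $p$, and their $p$-th entries sum to $A_p$.
- Each leaf carries an outcome $o$ from a fixed finite set, and completely positive maps $\mathcal E_p$ with $\mathcal E_p^*(I)=A_p$.

The *effect* of a node is $A_1\otimes\dots\otimes A_m$. Nodes of effect zero are deleted. The number of *rounds* is the depth of the tree.

This is the usual normal form. To obtain it, refine every local operation into Kraus operators and put $A_p=K^\dagger K$, where $K$ is the product of those applied so far by $p$. Conversely, if $K^\dagger K=\sum_l A^{(l)}$, then the operators $\sqrt{A^{(l)}}K^{+}$ form a measurement on the range of $K$, where $K^+$ is the pseudoinverse. The maps at a leaf are realized in the same way.

### 2.2 Semantics

A protocol is *almost-surely terminating* if the sum of the effects of its inner nodes at depth $r$ tends to zero. It then implements the instrument
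$$\mathcal J=\sum_{\text{leaves}}|o\rangle\langle o|\otimes\mathcal E_1\otimes\dots\otimes\mathcal E_m .$$
With one outcome this is a channel. With trivial output spaces it is a measurement $(M_o)$, where $M_o$ is the sum of the effects of the leaves with outcome $o$.

Let $\mathrm{LOCC}_r$, $\mathrm{LOCC}_{\rm fin}$ and $\mathrm{LOCC}_{\rm as}$ be the instruments implemented by protocols with at most $r$ rounds, by finite protocols, and by almost-surely terminating protocols. Let $\overline{\mathrm{LOCC}}$ be the closure of $\mathrm{LOCC}_{\rm fin}$. Truncating protocols gives
$$\mathrm{LOCC}_{\rm fin}\subseteq\mathrm{LOCC}_{\rm as}\subseteq\overline{\mathrm{LOCC}} .$$
Also $\operatorname{conv}\mathrm{LOCC}_r\subseteq \mathrm{LOCC}_{r+1}$, because one round can announce a random choice. Distances are measured in the diamond norm, which equals $\|\mathcal E^*(I)\|_\infty$ on a completely positive map $\mathcal E$.

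## 3 LOCC and the arithmetical hierarchy

### 3.1 Decision problems

As in [1], all input numbers are algebraic. Protocols may use arbitrary complex numbers.

**Definition 2.** For a class $\mathcal C$ of instruments we consider three problems.

- *Conversion.* Given states $\rho,\sigma$, does some channel in $\mathcal C$ map $\rho$ to $\sigma$?
- *Implementation.* Does a given instrument belong to $\mathcal C$?
- *Discrimination.* Given states $\rho_o$, prior probabilities $p_o$ and a number $a$, does some measurement in $\mathcal C$ satisfy $\sum_o p_o\operatorname{tr}(M_o\rho_o)\ge a$?

### 3.2 Completeness results

Recall that $\Sigma^0_1$ consists of the recursively enumerable sets and $\Pi^0_1$ of their complements. Hardness refers to many-one reductions.

| Problem | $\mathrm{LOCC}_{\rm fin}$ | $\mathrm{LOCC}_{\rm as}$ | $\overline{\mathrm{LOCC}}$ |
|---|---|---|---|
| Conversion | $\Sigma^0_1$-complete | $\Pi^0_1$-hard | $\Pi^0_1$-complete |
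| Implementation | $\Sigma^0_1$-complete | $\Pi^0_1$-hard | $\Pi^0_1$-complete |
| Discrimination | $\Sigma^0_1$-complete | $\Pi^0_1$-hard | $\Pi^0_1$-complete |

**Table 1.** LOCC problems in the arithmetical hierarchy.

**Theorem 1.** *The problems are classified as in Table 1. There is a fixed $d$ for which hardness holds under the following restrictions.*

1. *For conversion, $\rho$ is a fixed state of rank three on $\mathbb C^d\otimes\mathbb C^d$, and $\sigma$ has fixed dimension.*
2. *For implementation, the instrument is a measurement on $\mathbb C^d\otimes\mathbb C^2$ whose elements are product operators of rank one.*
3. *For discrimination, the states are equiprobable pure product states on $\mathbb C^d\otimes\mathbb C^2$, and $a$ is the optimum over all global measurements.*

The $\Pi^0_1$-hardness proof applies to every class between $\mathrm{LOCC}_{\rm as}$ and $\overline{\mathrm{LOCC}}$. It thus covers the infinite-round class of [8].

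For the classical counterpart, a *randomized function* is a table of rational probabilities $P(t\mid l,l')$. Alice holds $l$, Bob holds $l'$, and both must learn the output $t$. They communicate and use private coins of arbitrary bias. We take the output to be part of the transcript. A protocol is *perfectly secure* against semi-honest parties if, given one party's input and the output, the law of the transcript does not depend on the other input.

**Corollary 1.** *It is undecidable whether a randomized function has a perfectly secure protocol, even if Bob's input is one bit. The problem is $\Sigma^0_1$-hard for finite protocols and $\Pi^0_1$-hard for almost-surely terminating ones.*

### 3.3 The reduction

We give the construction here and the proofs in Appendix A. For real vectors, $\|\cdot\|$ is the $\ell_1$ norm.

**Definition 3.** A *branching system* of dimension $k$ has a nonzero start vector $c\in\mathbb Q_{\ge0}^k$ and two disjoint finite sets $G_1,G_2$ of rules. A rule $g$ consists of a nonzero $a_g\in\mathbb Q^k_{\ge0}$ and a vector $b_g\in\mathbb Q^k$ with $\|b_g\|\le\|a_g\|/4$.

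A *run* consists of vectors $c_w$ and weights $\lambda_{w,g}\ge0$, indexed by words $w\in\{1,2\}^*$, such that $c_\epsilon=c$ and
$$c_w=\sum_{g\in G_i}\lambda_{w,g}a_g,\qquad c_{wi}=\sum_{g\in G_i}\lambda_{w,g}b_g\qquad(i=1,2).\tag{1}$$
It is *finite* if only finitely many weights are nonzero. Its *usage* is the vector $u_g=\sum_w4^{-|w|}\lambda_{w,g}$.

By (1), $c_w\ge0$ and $\|c_w\|\le4^{-|w|}\|c\|$, so the usage is well defined. Call a vector $u\ge0$ *balanced* if, for $i=1,2$,
$$\beta_i:=\sum_{g\in G_i}u_gb_g\ge0,\qquad \sum_{g\in G_i}u_ga_g=c+\tfrac14(\beta_1+\beta_2).\tag{2}$$
Summing (1) shows that the usage of every run is balanced.

A pair of integer matrices is *mortal* if some product of them is zero. For a suitable fixed $n$, mortality of pairs of $n\times n$ matrices is $\Sigma^0_1$-complete. This follows from the reductions of [18, 6], applied to the Post correspondence instances of a fixed universal machine.

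**Lemma 1.** *From a pair of $n\times n$ integer matrices one can compute two branching systems, each with a rational balanced vector $u$, as follows.*

- *(a) If the pair is not mortal, the first system has a run of usage $u$. Otherwise it has no run.*
- *(b) If the pair is mortal, the second system has a finite run of usage $u$. Otherwise it has no finite run.*

*The systems have a fixed dimension $k\ge5$ and a bounded number of rules.*

Fix a branching system and a balanced $u$. Put $d=3k$, and let $\iota_0,\iota_1,\iota_2$ embed $\mathbb R^k$ as the three blocks of $\mathbb R^d$. Put $x_*=\iota_0c$, $s_1=1$ and $s_2=-1$. We define *atoms* $t$, each with a vector, a level and a weight, for $i=1,2$:

| Index | Vector $x_t$ | Level $j_t$ | Weight $\mu_t$ |
|---|---|---|---|
| $g\in G_i$ | $\iota_0a_g-\iota_ib_g$ | $s_i$ | $u_g/2$ |
| $1\le l\le k$ | $\iota_ie_l$ | $2s_i$ | $(\beta_i)_l/4$ |
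| $1\le l\le k$ | $\iota_ie_l-\iota_0e_l$ | $0$ | $(\beta_i)_l/4$ |

Equation (2) gives
$$\sum_t\mu_tx_t=x_*,\qquad\sum_t\mu_tj_tx_t=0.\tag{3}$$

Let $\omega(x)$ be the sum of the entries of $x$, with blocks 1 and 2 counted twice. The convex cone
$$\mathcal K=\{x:\omega(x)\ge\tfrac25\|x\|\}$$
contains every $x_t$ and every nonnegative vector. Define a linear map $L$ by
$$(Lx)_l=\frac{x_l+3\omega(x)}{(x_*)_l+3\omega(x_*)} .$$
It is invertible, since $1+3\omega(\mathbf 1)\ne0$. It sends $x_*$ to $\mathbf 1$, and nonzero vectors of $\mathcal K$ to strictly positive vectors.

Alice has dimension $d$, and Bob has any dimension at least two. Put
$$Y(j)=\operatorname{diag}(1+\tfrac j3,\,1-\tfrac j3,\,1,\dots,1),\qquad E_t=\operatorname{diag}(Lx_t)\otimes Y(j_t).$$
Each $E_t$ is positive definite, and (3) gives $\sum_t\mu_tE_t=I$.

**Lemma 2.** *Suppose the system has a run of usage $u$. Then there is an almost-surely terminating protocol with diagonal labels, whose outcomes are the atoms, such that the effects of the leaves with outcome $t$ are multiples of $E_t$ and sum to $\mu_tE_t$. If the run is finite, so is the protocol.*

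Call a product effect *atomic* if its diagonal is a nonnegative multiple of the diagonal of some $E_t$. Call a sequence of finite protocols *asymptotically atomic* if $\sum_{\text{leaves}}h(\text{effect})\to0$ for every continuous, positively homogeneous function $h$ on product effects that vanishes on the atomic ones. The converse of Lemma 2 covers arbitrary quantum protocols.

**Lemma 3.**

- *(a) If all leaves of some finite protocol have atomic effects, the system has a finite run.*
- *(b) If an asymptotically atomic sequence exists, the system has a run.*

It remains to find tasks that force atomic leaves. For measurements, we split each $E_t$ into rank-one operators with the same diagonal, up to a factor. For conversion, we apply the operators $\sqrt{E_t}$ to a state whose support has no local symmetry. Appendix A.4 carries this out.

*Example 1.* Take $k=1$, $c=1$, and one rule $(1,\frac14)$ in each $G_i$. The only run is $c_w=4^{-|w|}$, and it uses each rule with weight $8/7$. The resulting measurement on $\mathbb C^3\otimes\mathbb C^2$ lies in $\mathrm{LOCC}_{\rm as}$ but not in $\mathrm{LOCC}_{\rm fin}$.

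## 4 Value transformers

We now adapt expectation transformers to protocols. Fix a real linear functional $\Lambda$ with $|\Lambda(\mathcal J)|\le\|\mathcal J\|_\diamond$ on all Hermiticity-preserving maps. For a tuple $A=(A_1,\dots,A_m)$ of density matrices, the value of stopping is
$$F(A)=\max\big\{\Lambda\big(|o\rangle\langle o|\otimes\mathcal E_1\otimes\dots\otimes\mathcal E_m\big):\ o\text{ an outcome},\ \mathcal E_p^*(I)=A_p\big\},$$
where the $\mathcal E_p$ are completely positive. Every value in this set lies in $[-1,1]$.

Let $\operatorname{cav}_pV$ be the concave envelope of $V$ in its $p$-th argument. It is the supremum of the averages of $V$ over finite convex decompositions of $A_p$. Define
$$V_0=F,\qquad V_{r+1}=\max_p\operatorname{cav}_pV_r .$$
These functions increase with $r$ and take values in $[-1,1]$. By Carathéodory's theorem and quantifier elimination they are semialgebraic, hence measurable. Write $A^\circ=(I/d_1,\dots,I/d_m)$.

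**Lemma 4.** *The following laws hold.*

- *(Adequacy.) The supremum of $\Lambda$ over $\mathrm{LOCC}_r$ is $D\,V_r(A^\circ)$.*
- *(Upper invariance.) If $U\ge F$ and $U$ is concave in each argument separately, then $U\ge V_r$ for all $r$.*

*Proof.* Give a node the probability $\prod_p\operatorname{tr}A_p/D$ and normalize its labels to trace one. A round of party $p$ then becomes an arbitrary finite convex decomposition of the $p$-th label. The best contribution of a leaf is $D$ times its probability times $F$. Adequacy follows by induction on $r$. For the second law, $U\ge V_r$ implies $U=\operatorname{cav}_pU\ge\operatorname{cav}_pV_r$ for every $p$. ∎

## 5 Decidability of approximate LOCC over a real closed field

### 5.1 Polynomially many rounds suffice

**Theorem 2.** *Let $d=\max_pd_p$ and $R\ge1$. Every instrument in $\overline{\mathrm{LOCC}}$ is at distance less than*
$$\varepsilon_R=7mD\,(d^4/R)^{1/3}$$
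*from an instrument in $\mathrm{LOCC}_{R+m+1}$.*

The bound is independent of the output dimensions and the number of outcomes. The proof, in Appendix B, starts from the average of $V_0,\dots,V_{R-1}$. One more round raises this average by at most $2/R$ at every point, because the sum telescopes. Smoothing the average and adding a small quadratic polynomial gives an exact upper invariant.

### 5.2 Quantifier elimination

We use Tarski's theorem that first-order sentences over the reals with algebraic coefficients are decidable [21]. The next lemma is essentially in [8].

**Lemma 5.** *Given $r$, the dimensions and the outcomes, one can compute a first-order formula defining $\mathrm{LOCC}_r$.*

*Proof.* Consider a node of party $p$. To each child associate its $p$-th label together with the sum of the maps at the leaves below it. These pairs lie in a real vector space of known dimension $N$. By Carathéodory's theorem for cones, their sum is a nonnegative combination of at most $N$ of them. Keep those children, and multiply the data of party $p$ in their subtrees by the coefficients. The instrument is unchanged.

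We may thus assume that every node has at most $N$ children. Finitely many tree shapes remain. For each, Definition 1 is a semialgebraic condition on the labels and Choi matrices. ∎

**Corollary 2.** *The following numbers can be computed to any given precision: the optimal LOCC discrimination probability, the least trace distance to $\sigma$ reachable from $\rho$ under $\overline{\mathrm{LOCC}}$, and the distance of an instrument from $\overline{\mathrm{LOCC}}$.*

*Proof.* By Theorem 2, each is within $\varepsilon_R$ of its counterpart for $\mathrm{LOCC}_{R+m+1}$. The trace and diamond norms are first-order definable. So Lemma 5 lets us compare that counterpart with any rational number. ∎

This also proves the membership claims in Table 1. A problem for $\mathrm{LOCC}_{\rm fin}$ asks whether there is an $r$ for which a decidable condition holds, so it is in $\Sigma^0_1$. Since $\overline{\mathrm{LOCC}}$ is compact, a task is achievable in it exactly when, for every $R$, it is achievable within $\varepsilon_R$ in $\mathrm{LOCC}_{R+m+1}$. This is a $\Pi^0_1$ condition.

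## 6 Conclusion and future work

No algorithm decides exact LOCC conversion, implementation or optimal discrimination. By Lemma 5, the number of rounds needed for a task in $\mathrm{LOCC}_{\rm fin}$ has no computable bound in terms of its description. Once an error is allowed, polynomially many rounds suffice.

We have not determined the exact level of the problems for $\mathrm{LOCC}_{\rm as}$, nor the best exponent in Theorem 2. The reduction does not cover two qubits or perfect discrimination of orthogonal states. All our results concern a single copy, so the decidability of distillability is not addressed.

## A Proofs from Section 3

### A.1 Proof of Lemma 1

Let $Z_1,Z_2$ be the given matrices. Each construction below may stop early, after finding that the pair is a negative instance: mortal in (a), not mortal in (b). Since mortality is undecidable, some negative instance does not cause an early stop. We fix one and return its system whenever an early stop occurs. Unused coordinates can be added to give both systems the same dimension.

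**Part (a).** Take an integer $\Gamma$ larger than the squared operator norms of $Z_1$ and $Z_2$. On triples $(X,\tau,\theta)\in\mathbb R^{n\times n}\times\mathbb R\times\mathbb R$, consider the linear maps
$$(X,\tau,\theta)\mapsto(Z_iXZ_i^{T}/\Gamma,\ \tau/\Gamma,\ \theta),$$
starting from $(I,1,1)$. Use the linear coordinates $\operatorname{tr}X-\tau$, $\theta$, and $\theta+X_{ab}$ for $1\le a,b\le n$.

The operator norm of $X$ stays at most one, so all coordinates but the first stay nonnegative. After $r$ steps the first is $\Gamma^{-r}(\operatorname{tr}ZZ^T-1)$, where $Z$ is the corresponding product. As $Z$ has integer entries, this is negative exactly when $Z=0$.

Let $c$ be the starting point in these coordinates. Let $T_1,T_2$ be the matrices of the two maps, scaled by a positive rational so that their columns have norm at most $1/4$. Let $G_i$ consist of the rules $(e_l,T_ie_l)$. Equation (1) now says that $c_w\ge0$ and $c_{wi}=T_ic_w$. So a run exists exactly when the pair is not mortal.

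The usage of that run, on each $G_i$, is
$$\alpha=\sum_w4^{-|w|}c_w=\big(I-\tfrac14(T_1+T_2)\big)^{-1}c .$$
Compute the right-hand side and put $u=(\alpha,\alpha)$. If $u$ is not balanced, there is no run, and we stop early.

**Part (b).** *Stochastic matrices.* Put $q=n^2+1$. Identify $\mathbb R^{n\times n}$, by a rational linear isomorphism, with the zero-sum vectors of $\mathbb R^q$. Let $\eta$ be the uniform probability vector. Define $N_i$ by $N_i\eta=\eta$ and $N_iX=Z_iXZ_i^T/\Gamma$, and put $v=\eta+I_n/\Gamma$. Choose $\Gamma$ so large that $N_1,N_2$ are column-stochastic and $v$ is a probability vector.

Write $N_w$ and $Z_w$ for the products along a word $w$. Then $N_wv-\eta$ is a positive multiple of $Z_wZ_w^T$. Let $Q$ be the convex cone generated by all $N_wv$. A sum of positive semidefinite matrices vanishes only if every term does. Hence
$$\eta\in Q\iff\text{the pair is mortal}.\tag{4}$$

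*Rules.* The system has a start coordinate, with unit vector $c$, and two slots of size $q$. Write $\langle z\rangle_i$ for $z$ placed in slot $i$. The set $G_i$ has the following rules, for $1\le l\le q$ and $h=1,2$:
$$\begin{aligned}
&\text{drop: }\big(\langle e_l\rangle_{3-i},\,0\big), &&\text{stop: }\big(\langle N_iv\rangle_i,\,0\big),\\
&\text{pass: }\big(\langle N_ie_l\rangle_i,\,\tfrac14\langle e_l\rangle_h\big), &&\text{start: }(c,\,b_i).
\end{aligned}$$
The vectors $b_1,b_2\ge0$ are chosen below. They are supported on the slots, and $b_1$ is a positive multiple of $\langle\eta\rangle_1$.

*A finite run implies mortality.* Only start rules can be used at the root, and they cannot be used elsewhere. For $w\ne\epsilon$, equation (1) shows that slot $i$ of $c_w$ is a nonnegative multiple of $N_iv$, plus $4N_i$ applied to the sum of the slots of $c_{wi}$. In a finite run, $c_w=0$ for all long words. By backward induction, both slots of every $c_w$ with $w\neq\epsilon$ lie in $Q$. Since $c_1=b_1$, we get $\eta\in Q$, and (4) applies.

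*Threads.* We must prescribe a usage without knowing a zero product. To each nonempty word $w=iw'$ we associate a finite run from $\langle N_wv\rangle_i$, called its *thread*.

- In $G_{3-i}$, it drops the whole vector.
- In $G_i$, it uses the stop rule if $w'$ is empty.
- Otherwise it uses the pass rules into slot $h$ with weights $N_{w'}v$, where $h$ is the first letter of $w'$. It then continues with one quarter of the thread of $w'$.

Let $\phi(w)$ be the usage of this thread. Then $\|\phi(w)\|\le2\sum_{r\ge0}16^{-r}<3$. By (2), the start vector of a run is a linear function $\operatorname{root}(\cdot)$ of its usage.

For nonempty $w'$, the difference $\phi(iw')-\phi(w')/16$ is a linear function of $\operatorname{root}(\phi(w'))$ that depends only on $i$. So $\phi(iw')=\Phi_i\phi(w')$ for two fixed linear maps $\Phi_i$. The spans of $\{\phi(w):|w|\le r\}$ therefore stabilize as soon as two consecutive ones agree. We can thus compute thread usages that form a basis of the span $S$ of all $\phi(w)$. Let $y_*$ be the sum of this basis.

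*Choice of the usage.* Find a rational $y_0\in S$ with $\operatorname{root}(y_0)=\langle\eta\rangle_1$. If $Z_w=0$, then $\phi(1w)$ is such a vector. So if there is none, the pair is not mortal, and we stop early.

All coordinates of $y_*$ in the chosen basis equal one. Hence we can compute a rational $\varepsilon>0$ such that
$$y_*+\varepsilon(y_0-y)\text{ is a nonnegative combination of thread usages}\tag{5}$$
for every $y\in S$ with $\|y\|\le3$. Put
$$b_1=\delta\varepsilon\langle\eta\rangle_1,\qquad b_2=\delta\operatorname{root}(y_*),$$
with a rational $\delta>0$ that makes both norms at most $1/4$. Let $u$ be $1$ on the two start rules and $\frac\delta4(y_*+\varepsilon y_0)$ on the others. By (5) with $y=0$, the latter part is the usage of a run from $(b_1+b_2)/4$. Therefore $u$ is balanced.

*Mortality gives a finite run of usage $u$.* Suppose $Z_w=0$, and put $y=\phi(1w)$. Use the start rules at the root. Below child 1, use $\delta\varepsilon$ times the thread of $1w$. Below child 2, use $\delta$ times the combination of threads in (5). Its start vector is $b_2$, because $\operatorname{root}(y_0-y)=0$. The total usage of the rules other than start is
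$$\tfrac\delta4\big(\varepsilon y+y_*+\varepsilon(y_0-y)\big)=\tfrac\delta4(y_*+\varepsilon y_0).\qquad∎$$

### A.2 Proof of Lemma 2

Alice's labels have the form $\operatorname{diag}(Lx)$, and we describe them by $x$. For each word $w$, the protocol has a node with $x=\iota_0c_w$ and Bob's label $4^{-|w|}Y(0)$. For $w=\epsilon$ this is the root. From that node the parties proceed as follows.

1. Bob splits $Y(0)=\frac12Y(s_1)+\frac12Y(s_2)$, which selects a side $i$.
2. Alice splits $\iota_0c_w=\sum_{g\in G_i}\lambda_{w,g}(\iota_0a_g-\iota_ib_g)+\iota_ic_{wi}$. Every summand but the last gives a leaf.
3. On the last, Bob splits $Y(s_i)=\frac12Y(2s_i)+\frac12Y(0)$.
4. At level $2s_i$, Alice splits $\iota_ic_{wi}=\sum_l(c_{wi})_l\,\iota_ie_l$ into leaves.
5. At level $0$, she splits $\iota_ic_{wi}=\sum_l(c_{wi})_l(\iota_ie_l-\iota_0e_l)+\iota_0c_{wi}$. The last summand gives the node of $wi$, and the others give leaves.

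All of Alice's summands lie in $\mathcal K$, so all labels are positive semidefinite. Every leaf has a multiple of some $E_t$ as its effect, and we give it outcome $t$.

The atom of rule $g$ receives total weight $\frac12\sum_w4^{-|w|}\lambda_{w,g}=u_g/2$. Each of the two atoms indexed by $(i,l)$ receives $\frac14\sum_w4^{-|w|}(c_{wi})_l=(\beta_i)_l/4$. The nodes of words of length $r$ have total effect $O(8^{-r})$, so the protocol terminates almost surely. It is finite if the run is. ∎

### A.3 Proof of Lemma 3

To a node $(A,B)$ associate the point
$$x=\frac{B_{11}+B_{22}}2\,L^{-1}(A_{11},\dots,A_{dd}),\qquad j=3\,\frac{B_{11}-B_{22}}{B_{11}+B_{22}}\in[-3,3],$$
with $j=0$ if the denominator vanishes. These points have four properties.

- The root is $(x_*,0)$.
- A round of Alice writes $x$ as a sum and keeps $j$.
- A round of Bob replaces $(x,j)$ by points $(p_lx,j_l)$, where $p_l\ge0$, $\sum_lp_l=1$ and $\sum_lp_lj_l=j$.
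- An atomic effect has $x=0$, or has the form $(\lambda x_t,j_t)$ with $\lambda>0$.

Let $P_j$ be the convex cone generated by the vectors of the atoms of level $j$. It is closed and contained in $\mathcal K$.

**Part (a).** Let $C\subseteq\mathbb R^k_{\ge0}$ be the set of vectors, including zero, from which the rules admit a finite run. It is a convex cone. Define convex cones
$$W_0=P_0+\iota_0C,\qquad W_{s_i}=P_{s_i}+\iota_iC,\qquad W_{2s_i}=P_{2s_i}.$$
We claim that, for each $x\neq0$, the integers $j$ with $x\in W_j$ are consecutive. There are three cases.

- Let $x\in W_1\cap W_{-1}$. Then blocks 1 and 2 of $x$ vanish, so $x=\iota_0z$. For each $i$ there are weights with $z=\sum_{G_i}\lambda_ga_g$ and $\sum_{G_i}\lambda_gb_g\in C$. Hence $z\in C$ and $x\in W_0$.
- Let $x\in W_0\cap W_{2s_i}$. Then $x=\iota_iz$, and comparing blocks gives $z\in C$. Hence $x\in W_{s_i}$.
- Cones whose levels differ by three or more use disjoint blocks, so they meet only in zero.

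For nonintegral $j\in[-2,2]$ put $W_j=W_{\lfloor j\rfloor}\cap W_{\lceil j\rceil}$. For $|j|>2$ put $W_j=\{0\}$. Now every $W_j$ is a convex cone, and for every $x$ the set $\{j:x\in W_j\}$ is an interval.

The property $x\in W_j$ therefore passes from the children of a node to the node itself. It holds at atomic leaves, so it holds at the root. Finally, $\iota_0c\in W_0$ gives $c\in C$, again by comparing blocks.

**Part (b).** *An invariant.* Consider the simple random walk on $\{-2,\dots,2\}$, started at $j$ and stopped at $\pm2$. A *schedule* assigns to each finite path $\gamma$ of this walk a payment in the cone $P_{j'}$, where $j'$ is the last level of $\gamma$. The path of length zero is included. Define
$$f(x,j)=\inf_{\text{schedules}}\ \mathbb E\,\big\|x-\text{(sum of the payments along the walk)}\big\|.$$

Schedules can be added and scaled, so $f(\cdot,j)$ is sublinear. It satisfies $0\le f(x,j)\le\|x\|$, so it is Lipschitz, and it vanishes on $P_j$. Paying nothing at the start shows that
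$$f(x,j)\le\tfrac12f(x,j-1)+\tfrac12f(x,j+1)\qquad(|j|\le1).$$

Interpolate $f$ linearly in $j$. For $2<|j|\le3$ put $f(x,j)=f(x,\pm2)+(|j|-2)\|x\|$, with the sign of $j$. The slopes inside $[-2,2]$ have absolute value at most $\|x\|$. So the extension is convex in $j$, and it is still sublinear in $x$. It follows that every finite protocol satisfies
$$f(x_*,0)\le\sum_{\text{leaves}}f(x,j).$$

Both $x$ and $jx$ are linear in the effect $A\otimes B$, and $f(x,j)\le2\|x\|$. Thus $f$ defines a continuous, positively homogeneous function of the effect, which vanishes on atomic effects. The hypothesis gives $f(x_*,0)=0$.

*An exact schedule.* Take schedules from level 0 whose costs tend to zero. Every path ending at $\pm2$ has positive probability, so the payments along it have a sum tending to $x_*$. All payments lie in $\mathcal K$, where $\omega$ dominates $\frac25\|\cdot\|$. Each individual payment therefore stays bounded. A diagonal subsequence converges to a schedule whose payments sum to exactly $x_*$ along every path ending at $\pm2$.

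*The run.* Let $\operatorname{rem}(\gamma)$ be $x_*$ minus the payments along $\gamma$, including the last one. For $w=i_1\cdots i_r$, let $\gamma_w$ be the path $0,s_{i_1},0,\dots,s_{i_r},0$.

Completing $\gamma_w$ by $s_i,2s_i$ shows that $\operatorname{rem}(\gamma_w)\in P_{s_i}+P_{2s_i}$. This holds for both $i$, so $\operatorname{rem}(\gamma_w)=\iota_0c_w$ for some $c_w$. Similarly $\operatorname{rem}(\gamma_ws_i)\in P_{2s_i}$, so it equals $\iota_iz$ for some $z$. The next two payments after $\gamma_w$ along $\gamma_{wi}$ are thus
$$\iota_0c_w-\iota_iz\in P_{s_i},\qquad \iota_iz-\iota_0c_{wi}\in P_0 .$$
The second membership forces $z=c_{wi}$. The first then supplies the weights in (1). Finally, the initial payment $\iota_0(c-c_\epsilon)$ lies in $P_0$, which forces $c_\epsilon=c$. ∎

### A.4 Proof of Theorem 1

Membership was shown in Section 5.2. For hardness, we attach to a branching system and a balanced $u$ one instance of each problem, with two properties.

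- A run of usage $u$ solves it in $\mathrm{LOCC}_{\rm as}$, and a finite such run solves it in $\mathrm{LOCC}_{\rm fin}$.
- A solution in $\mathrm{LOCC}_{\rm fin}$ gives a finite protocol with atomic leaves, and a solution in $\overline{\mathrm{LOCC}}$ gives an asymptotically atomic sequence.

By Lemmas 1 and 3, this reduces mortality to the first column of Table 1, and its complement to the other two columns.

**Implementation and discrimination.** Let Bob have dimension two. For sign vectors $\zeta\in\{\pm1\}^d$ and $\zeta'\in\{\pm1\}^2$, put
$$\psi_{t,\zeta,\zeta'}=\sqrt{E_t}\,(\zeta\otimes\zeta'),\qquad M_{t,\zeta,\zeta'}=2^{-d-2}\mu_t\,\psi_{t,\zeta,\zeta'}\psi_{t,\zeta,\zeta'}^\dagger .$$
The sum over the signs is $\mu_tE_t$, so these product operators form a measurement. Delete zero elements and merge proportional ones. Call the result $(M_o)$, let $N$ be its number of outcomes, and let $\Pi_o$ be the rank-one projector onto the range of $M_o$. Each $\Pi_o$ is atomic.

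The implementation instance is $(M_o)$. The discrimination instance has the equiprobable states $\Pi_o$ and threshold $2d/N$. Any measurement $M'$ has success probability
$$\frac{2d-\ell(M')}N,\qquad\text{where }\ \ell(M')=\sum_o\operatorname{tr}\big(M'_o(I-\Pi_o)\big)\ge0 .$$
Since $\ell(M)=0$, the threshold is the global optimum. Any solution $M'$ of either instance has $\ell(M')=0$.

Given a run of usage $u$, take the protocol of Lemma 2. At each leaf, let both parties split their labels according to the signs. This implements $M$.

Conversely, if a finite protocol has $\ell=0$, each leaf has a multiple of some $\Pi_o$ as its effect, and is atomic. Now suppose $\ell\to0$ along a sequence of finite protocols. Let $h$ be continuous, positively homogeneous and zero on atomic effects. By compactness, for each $\varepsilon>0$ there is a constant $C_\varepsilon$ such that
$$|h(E)|\le\varepsilon\operatorname{tr}E+C_\varepsilon\operatorname{tr}\big(E(I-\Pi_o)\big)$$
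for all $o$ and all product effects $E$. Summing over the leaves gives $\sum|h|\le2d\varepsilon+C_\varepsilon\ell$. So the sequence is asymptotically atomic.

**Conversion.** Let both parties have dimension $d=3k\ge15$. Identify $\mathbb C^d\otimes\mathbb C^d$ with the $d\times d$ matrices, so that a product operator acts as $Z\mapsto XZX'$. Put
$$\Delta=\operatorname{diag}(1,2,3,\ 4,4,\ 5,5,5,\ 6,6,6,6,\ 7,8,9,\dots),\qquad J=\Delta^2+\sum_{l<d}e_{l+1}e_l^T ,$$
where the remaining entries of $\Delta$ are distinct. Let $\mathcal S=\operatorname{span}\{I,\Delta,J\}$.

**Lemma 6.** *A product operator that maps $\mathcal S$ into $\mathcal S$ either annihilates $\mathcal S$ or is a multiple of the identity.*

*Proof.* An element of $\mathcal S$ with a nonzero coefficient of $J$ is bidiagonal with nonzero subdiagonal, so it has corank at most one. The only nonzero elements of larger corank are the multiples of $\Delta-4I$, $\Delta-5I$ and $\Delta-6I$. Their coranks are 2, 3 and 4.

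Suppose $0\ne X\mathcal SX'\subseteq\mathcal S$. Then $X$ and $X'$ have corank at most four. For nonzero $Z\in\mathcal S$, the matrix $XZX'$ has corank at most $12<d$. So the map is injective on $\mathcal S$. Its image therefore contains $I$, and $X,X'$ are invertible.

The map now preserves rank, so the three special matrices are eigenvectors of it. They are pairwise independent and lie in the plane spanned by $I$ and $\Delta$. The map is thus scalar on that plane. After rescaling, $X'=X^{-1}$ and $X\Delta=\Delta X$.

Write $XJX^{-1}=\alpha I+\beta\Delta+\gamma J$. The eigenvalues $1,2,3$ of $\Delta$ are simple, so $e_1,e_2,e_3$ are left and right eigenvectors of $X$. Comparing diagonal entries gives $l^2=\alpha+\beta l+\gamma l^2$ for $l=1,2,3$. Hence $XJ=JX$. Since $e_1$ is cyclic for $J$ and is an eigenvector of $X$, the matrix $X$ is scalar. ∎

Let $\rho$ be the normalized projector onto $\mathcal S$. With $K_t=\sqrt{E_t}$, an invertible product operator, put
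$$\sigma=\sum_t\mu_t\,|t\rangle\langle t|\otimes K_t\rho K_t^\dagger ,$$
where Alice holds the register $t$. Given a run of usage $u$, the protocol of Lemma 2 converts $\rho$ into $\sigma$. At each leaf, the Kraus operators are the square roots of the labels, and Alice records $t$.

Conversely, take finite protocols whose outputs on $\rho$ tend to $\sigma$. Let Alice measure the register $t$ at the end, which preserves this limit. Refine the final local maps into Kraus operators. Each leaf now has an outcome $t$ and a product operator $K$, and its effect is $K^\dagger K$.

For each leaf, place mass $\|K\|_2^2$ at $(t,K/\|K\|_2)$, where $\|\cdot\|_2$ is the Frobenius norm. This gives measures of total mass $d^2$ on a compact space. Pass to a subsequence with weak limit $\nu$, and let $\nu_t$ be the part of $\nu$ with outcome $t$. Then
$$\int K\rho K^\dagger\,d\nu_t(K)=\mu_tK_t\rho K_t^\dagger .\tag{6}$$

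Comparing supports, $K_t^{-1}K$ maps $\mathcal S$ into itself for $\nu_t$-almost every $K$. By Lemma 6, either $K\mathcal S=0$ or $K$ is a multiple of $K_t$. Operators of the first kind contribute nothing to (6). So those of the second kind have $\nu_t$-mass $\mu_t\|K_t\|_2^2$.

These masses add up to $\operatorname{tr}\sum_t\mu_tE_t=d^2$, which is the whole mass of $\nu$. Hence $\nu$ is concentrated on operators with atomic effects, and the subsequence is asymptotically atomic.

If one finite protocol converts $\rho$ into $\sigma$ exactly, apply the same argument to the constant sequence. It shows that every leaf of the refined protocol is atomic. ∎

### A.5 Proof of Corollary 1

Let Bob have dimension two, and let $P(t\mid l,l')$ be the diagonal entry of $\mu_tE_t$ at $(l,l')$. These numbers are rational.

Classical protocols correspond to protocol trees with diagonal labels, where $A_{ll}B_{l'l'}$ is the probability of reaching a node on inputs $(l,l')$. At a leaf with output $t$, security says that $A_{ll}B_{l'l'}/P(t\mid l,l')$ depends on neither input. The diagonal entries of $E_t$ are all positive. So security holds exactly when each leaf with output $t$ has a multiple of $E_t$ as its effect.

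Lemma 2 theref 
ore turns a run of usage $u$ into a correct and secure protocol, which is finite if the run is. Conversely, a finite secure protocol has atomic leaves, and the truncations of an almost-surely terminating one are asymptotically atomic. Lemmas 1 and 3 complete the proof. ∎

## B Proof of Theorem 2

Put $\kappa=(\pi^2d^4/R)^{1/3}$, so that $3mD\kappa<\varepsilon_R$. We may assume $\kappa<1$, since two instruments are at distance at most two. Fix $\Lambda$ as in Section 4.

**Averaging.** Let $W=\frac1R\sum_{r=0}^{R-1}V_r$. Then $F\le W\le V_R$. The function $C_p=\frac1R\sum_{r=0}^{R-1}\operatorname{cav}_pV_r$ is concave in $A_p$, and
$$0\le C_p-W\le\frac1R\sum_{r=0}^{R-1}(V_{r+1}-V_r)\le\frac2R.\tag{7}$$

**Smoothing.** For each party $p$, fix a Frobenius-orthonormal basis $(H_a)$ of the traceless Hermitian matrices. Put
$$\xi_p=I/d_p+\sum_a\theta_aH_a ,$$
where all the $\theta_a$, for all parties, are independent with density
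$$g(\theta)=d^2\cos^2(\pi d^2\theta/2)\qquad\text{on }[-d^{-2},d^{-2}].$$
The perturbation has operator norm at most $d_p/d^2\le1/d_p$. So $\xi_p$ is a random density matrix with mean $I/d_p$. Define
$$A^\xi=\big((1-\kappa)A_p+\kappa\xi_p\big)_p,\qquad G(A)=\mathbb E\,W(A^\xi).$$
We need three estimates on $G$.

**Lower bound.** Take an outcome and maps $\mathcal E_p$ attaining $F(A)$. Take any completely positive maps $\mathcal E'_p$ with $\mathcal E_p'^*(I)=\xi_p$. The maps $(1-\kappa)\mathcal E_p+\kappa\mathcal E'_p$ are admissible for $A^\xi$. Their tensor product is a convex combination of terms with values in $[-1,1]$, and the optimal term has weight $(1-\kappa)^m\ge1-m\kappa$. Therefore
$$G(A)\ge\mathbb E\,F(A^\xi)\ge F(A)-2m\kappa.\tag{8}$$

**Value at the root.** Each component of $(A^\circ)^\xi$ has mean $I/d_p$. Apply Jensen's inequality to one party at a time, using $V_r\le\operatorname{cav}_pV_r\le V_{r+1}$. This gives
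$$G(A^\circ)\le\mathbb E\,V_R\big((A^\circ)^\xi\big)\le V_{R+m}(A^\circ).\tag{9}$$

**Curvature.** Fix $p$, and condition on the noise of the other parties. Write $W=C_p-e$, where $0\le e\le2/R$ by (7). The function $\mathbb E\,C_p(A^\xi)$ is concave in $A_p$.

For the other term, let $\varphi=\prod_ag(\theta_a)$ be the joint density for party $p$, extended by zero. It is continuously differentiable with Lipschitz gradient. In the interior of its support, for any direction $h$,
$$-\partial_h^2\varphi=-\varphi\,(\partial_h\log\varphi)^2-\varphi\,\partial_h^2\log\varphi\ \le\ \varphi\sum_ah_a^2\,(-\log g)''(\theta_a).$$
The function $g\,(-\log g)''$ is the constant $\pi^2d^6/2$ on an interval of length $2d^{-2}$. So the right-hand side is nonnegative and has integral $\pi^2d^4\|h\|_2^2$.

Moving $A_p$ in a traceless direction $H$ amounts to translating $\varphi$ in a direction $h$ with $\|h\|_2=\frac{1-\kappa}{\kappa}\|H\|_2$. Differentiating under the integral, the second derivative of $-\mathbb E\,e(A^\xi)$ along $H$ is at most
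$$\frac2R\cdot\frac{\pi^2d^4}{\kappa^2}\,\|H\|_2^2=2\kappa\|H\|_2^2 .$$
The second derivative of $-\kappa\operatorname{tr}A_p^2$ along $H$ is $-2\kappa\|H\|_2^2$. After averaging over the other parties' noise, we conclude that $G(A)-\kappa\operatorname{tr}A_p^2$ is concave in $A_p$.

**The invariant.** Put
$$U(A)=G(A)+\kappa\sum_p\big(1-\operatorname{tr}A_p^2\big)+2m\kappa .$$
This function is concave in each argument, and $U\ge F$ by (8). By Lemma 4 and (9), every $\mathcal J\in\overline{\mathrm{LOCC}}$ satisfies
$$\Lambda(\mathcal J)\le D\,U(A^\circ)\le\sup_{\mathcal J'\in\mathrm{LOCC}_{R+m}}\Lambda(\mathcal J')+3mD\kappa .$$

This holds for every $\Lambda$ of dual norm at most one. By the separation theorem, the distance from $\mathcal J$ to $\operatorname{conv}\mathrm{LOCC}_{R+m}$ is at most $3mD\kappa<\varepsilon_R$. That convex hull is contained in $\mathrm{LOCC}_{R+m+1}$. ∎
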